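# Prescribing scalar curvature in a Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of the set of value distributions of scalar curvature in an arbitrary Kähler class. It is a convex set. For a polarized manifold it is cut out by one linear inequality for each test configuration. Every smooth function satisfying these inequalities uniformly is exactly the scalar curvature of a metric in the class, up to a diffeomorphism matching the volume forms. We also extend Donaldson's formula for the infimum of the Calabi functional to all superlinear convex integrands and all $L^q$ norms, $1<q\le\infty$.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge1$, and let $\mathcal H$ be its space of smooth Kähler potentials. For $u\in\mathcal H$ put
$$\omega_u=\omega+dd^cu,\qquad \mu_u=\omega_u^n\Big/\!\int_X\omega^n,\qquad s_u=S(\omega_u)-\bar S,$$
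where $S$ is the scalar curvature and $\bar S$ is its average. Write $\mu=\mu_0$.

Kazdan and Warner [KW] determined which functions are scalar curvatures of Riemannian metrics. We study the same question, up to diffeomorphism, for metrics in a fixed Kähler class.

### Previous results

* **Constant scalar curvature.** The uniform Yau–Tian–Donaldson conjecture was proved by Trusiani [Tr], following Chen–Cheng [CC] and Li [L1, L2]. Other versions are due to Boucksom–Jonsson [BJ2] and Darvas–Zhang [DZ].
* **The variance.** Donaldson [Do] bounded $\inf_u\|s_u\|_{L^2}$ below by normalized Donaldson–Futaki invariants and conjectured equality. The lower bound has $L^q$ versions [Do, H1]. Xia [Xi] proved the analogous equality on the metric completion of $\mathcal H$. Hisamoto [H2] recently proved Donaldson's conjecture. The preprint [P1] relates optimal destabilizing rays to an $L^q$ version of the Calabi energy.
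* **Positivity and almost constancy.** Positive scalar curvature in a fixed class is studied through shifted K-stability in [P2]. Metrics of almost constant scalar curvature on K-semistable manifolds are studied in [P3].

These results concern constant functions or a single statistic of $s_u$. We treat arbitrary functions and the whole distribution.

### Results

For an integrable function $g$ on a probability space, let $g^\uparrow:(0,1)\to\mathbb R$ be its nondecreasing rearrangement, that is, its quantile function. We rearrange $s_u$ with respect to $\mu_u$. Let $\mathcal Q$ be the cone of nondecreasing $Q\in L^1(0,1)$ with $\int Q=0$, and write $\langle Q,P\rangle=\int_0^1QP$.

Let $M$ be the K-energy, with $M(0)=0$. Let $\mathcal R$ be the set of finite-energy geodesic rays $\ell$ starting at $0$. Each has an initial velocity $\dot\ell\in L^1(\mu)$. Put
$$\mathbf M(\ell)=\lim_{t\to\infty}\frac{M(\ell_t)}t,\qquad P_\ell=\dot\ell^{\,\uparrow},\qquad \|\ell\|=\int_0^1\Big|P_\ell-\int_0^1P_\ell\Big|.$$
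A ray is *trivial* if $\|\ell\|=0$, equivalently if $\ell_t=ct$.

In the *polarized case* $\omega\in c_1(L)$, normal ample test configurations define a subset $\mathcal T\subset\mathcal R$. For $\ell\in\mathcal T$ these quantities are algebraic. The slope $\mathbf M(\ell)$ is the non-Archimedean K-energy [BHJ, L1], and $P_\ell$ is the quantile function of the Duistermaat–Heckman measure [H1].

**Definition.** For $Q\in\mathcal Q$ put
$$\mathbf M_Q(\ell)=\mathbf M(\ell)+\langle Q,P_\ell\rangle .$$
Call $Q$ *semistable* if $\mathbf M_Q\ge0$ on $\mathcal R$. Call it *stable* if $\mathbf M_Q(\ell)\ge\delta\|\ell\|$ on $\mathcal R$ for some $\delta>0$.

In the polarized case, **$\mathcal R$ may be replaced by $\mathcal T$ in this definition and in all the statements below** (§6).

**Theorem A (prescribed scalar curvature).** *Let $f\in C^\infty(X)$ with $\int f\mu=0$. If $f^\uparrow$ is stable, there are $u\in\mathcal H$ and a diffeomorphism $\Phi$ isotopic to the identity such that*
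$$\Phi^*\omega^n=\omega_u^n,\qquad S(\omega_u)=\bar S+f\circ\Phi. \tag{1}$$
*Conversely, if (1) has a solution, then $f^\uparrow$ is semistable.*

*For $f\not\equiv0$, the number*
$$\lambda_0(f)=\max\Big\{0,\ \sup_{\ell\ \mathrm{nontrivial}}\frac{-\mathbf M(\ell)}{\langle f^\uparrow,P_\ell\rangle}\Big\}$$
*is finite. Problem (1) for $\lambda f$ is solvable if $\lambda>\lambda_0(f)$ and unsolvable if $0\le\lambda<\lambda_0(f)$.*

We make no claim at the single value $\lambda=\lambda_0(f)$.

**Theorem B (the moment body).** *For $1\le q<\infty$, the closure of $\{s_u^\uparrow:u\in\mathcal H\}$ in $L^q(0,1)$ is the set of semistable $Q\in\mathcal Q\cap L^q$. Its closure in $L^\infty$ is the set of semistable $Q\in\mathcal Q\cap C^0[0,1]$. In particular, these closures are convex.*

Scalar curvature is a moment map, by work of Fujiki and Donaldson, and monotone functions play the role of a Weyl chamber [BFR]. So Theorem B is an analogue of Kirwan's convexity theorem.

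**Corollary C.** *In the polarized case the following are equivalent.*

1. *$(X,L)$ is K-semistable.*
2. *Problem (1) is solvable for every smooth $f\not\equiv0$ of mean zero.*
3. *For every smooth $g$ with $\min g<\bar S<\max g$, there are $u\in\mathcal H$ and a diffeomorphism $\Phi$ with $S(\omega_u)=g\circ\Phi$.*
4. *$\inf_{u\in\mathcal H}\|s_u\|_{C^0}=0$.*

**Theorem D (Donaldson's formula for convex functionals).** *Let $\psi:\mathbb R\to\mathbb R$ be convex, with finite conjugate $\psi^*$. Then*
$$\inf_{u\in\mathcal H}\int_X\psi^*(s_u)\,\mu_u=\sup_{\ell\in\mathcal R}\Big(-\mathbf M(\ell)-\int_0^1\psi(P_\ell)\Big). \tag{2}$$
*If $1<q\le\infty$, $\frac1p+\frac1q=1$ and $N_p(\ell)=\inf_{c\in\mathbb R}\|P_\ell-c\|_{L^p}$, then*
$$\inf_{u\in\mathcal H}\|s_u\|_{L^q(\mu_u)}=\max\Big\{0,\ \sup_{0<N_p(\ell)<\infty}\frac{-\mathbf M(\ell)}{N_p(\ell)}\Big\}. \tag{3}$$

To my knowledge, the following are new: Theorem A for $f\not\equiv0$, Theorem B, the characterizations 2 and 3 in Corollary C, and formula (2) for general $\psi$. The case $q=2$ of (3) is Hisamoto's theorem. I claim no priority for the ray form of (3) or for condition 4, which may overlap with [P1, P3].

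### Method

The starting point is an idea of Aubin-Frankowski, Sodini and Stefanelli [AFSS]. They replace the vector relation $a\in\partial\phi(u)$ by the scalar inequalities
$$\phi(u)-\phi(v)\le\alpha\,d(u,v)\quad\text{for all }v.$$
They then treat the slope bound $\alpha$ as an independent unknown with cost $\psi^*(\alpha)$.

We replace the number $\alpha$ by a distribution $Q$, and $\alpha\,d(u,v)$ by
$$d_Q(u,v)=\langle Q,\xi_u(v)^\uparrow\rangle,$$
where $\xi_u(v)$ is the initial velocity of the geodesic from $u$ to $v$. The inequality $M(u)-M(v)\le d_Q(u,v)$ holds for $Q=s_u^\uparrow$, and this gives the necessary conditions.

Conversely, stability makes $M+d_Q(0,\cdot)$ coercive. We do not minimize this nonsmooth functional. Instead we observe that the a priori estimate for an equation $s_u=G(u)$ needs only a sup bound and one scalar inequality on $G(u)$. This leaves enough freedom to take for $G(u)$ a smooth rearrangement of $f$. Formula (2) is the resulting null-minimization principle of Brezis–Ekeland–Nayroles type.

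Leray–Schauder degree along a Chen-type continuity path with twist $\mathrm{Ric}(\omega)+K\omega$ also appears in [H2]. There the equation is coupled to an $\varepsilon$-geodesic, which we do not need.

## 2. Background

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\mathrm{Ric}(\omega)=-dd^c\log\omega^n$ and $\Delta_u=\mathrm{tr}_u\,dd^c$. With $F_u=\log(\omega_u^n/\omega^n)$,
$$S(\omega_u)=-\Delta_uF_u+\mathrm{tr}_u\mathrm{Ric}(\omega).$$
For a closed real $(1,1)$-form $\eta$, the number $\bar\eta=\int\mathrm{tr}_u\eta\,\mu_u$ does not depend on $u$. The functionals $E$, $J_\eta$ and $M$ vanish at $0$ and have differentials $\mu_u$, $(\mathrm{tr}_u\eta-\bar\eta)\mu_u$ and $-s_u\mu_u$. With $H(u)=\int F_u\mu_u\ge0$ we have $M=H-J_{\mathrm{Ric}(\omega)}$.

Let $(\mathcal E^1,d_1)$ be Darvas's completion of $\mathcal H$. Geodesics always mean psh geodesics, the upper envelopes of subgeodesics. We use the following known results.

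**(G1)** [Ch, Be, Da] The geodesic $\gamma$ from $u\in\mathcal H$ to $v\in\mathcal H$ is $C^1$ on $[0,1]\times X$. The law of $\dot\gamma_0$ under $\mu_u$ equals that of $\dot\gamma_1$ under $\mu_v$, and
$$\int\dot\gamma_0\,\mu_u=E(v)-E(u),\qquad\int|\dot\gamma_0|\,\mu_u=d_1(u,v).$$
Geodesics in $\mathcal E^1$ are monotone in their endpoints and commute with decreasing limits. Also $d_1(v,v')=E(v)+E(v')-2E(v\wedge v')$, where $v\wedge v'\in\mathcal E^1$ is the largest $\omega$-psh function below $v$ and $v'$.

**(G2)** [BB, BBEGZ, BDL1] The functional $M$ extends to a lower semicontinuous, geodesically convex function on $\mathcal E^1$. Its sublevel sets meet closed balls in compact sets. Limits of geodesics are geodesics.

Hence, by Arzelà–Ascoli, unit-speed geodesics $\gamma^j$ from $0$ whose lengths tend to infinity (or are infinite) and which satisfy $M(\gamma^j_t)\le t$ subconverge locally uniformly to a ray.

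**(G3)** [DR, CC] On $\mathcal H\cap\{E=0\}$ we have $|J_\eta|\le C_\eta(1+d_1(0,\cdot))$ and $J_\omega\ge C^{-1}d_1(0,\cdot)-C$. Here $J_\omega$ is Aubin's functional $I-J$.

**(G4)** [BB], [BDL2, Lemma 3.3] Let $\theta$ be Kähler, $r\ge0$, and $\gamma$ the geodesic from $u\in\mathcal H$ to $v\in\mathcal E^1$. Then
$$(M+rJ_\theta)(u)-(M+rJ_\theta)(v)\le\int\big(s_u-r(\mathrm{tr}_u\theta-\bar\theta)\big)\dot\gamma_0\,\mu_u .$$

**(G5)** [CC, I, Theorem 1.2] Suppose $u\in\mathcal H$ satisfies $\Delta_uF_u=-g+\mathrm{tr}_u\eta$, with $g$ and $\eta$ smooth. For $p<\infty$, the quantity $\|u-\sup u\|_{W^{4,p}}+\|F_u\|_{W^{2,p}}$ is bounded in terms of $(X,\omega)$, $p$, and upper bounds for $\|g\|_\infty$, $\|\eta\|_\infty$ and $H(u)$.

It is essential that no derivative of $g$ enters (G5).

**Rearrangements.** We use the classical inequalities
$$\int gh\le\langle g^\uparrow,h^\uparrow\rangle,\qquad\|g^\uparrow-h^\uparrow\|_q\le\|g-h\|_q .$$
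For $Q\in\mathcal Q$, the function $\widehat Q(t)=\int_t^1Q$ is concave, nonnegative, and zero at $0$ and $1$. For nondecreasing $P\in L^1(0,1)$, the negative part of $QP$ is integrable, and Tonelli's theorem gives
$$\langle Q,P\rangle=\int_{(0,1)}\widehat Q\,dP\in[0,\infty]. \tag{4}$$
If $Q\ne0$, concavity gives $\widehat Q(t)\ge c\,t(1-t)$ with $c>0$. Since $2\int t(1-t)\,dP=\iint|P(s)-P(t)|\,ds\,dt$, we obtain
$$\langle Q,P_\ell\rangle\ge c_Q\|\ell\|\quad\text{with } c_Q>0\text{ whenever }Q\neq0. \tag{5}$$

## 3. The slope inequality and openness of stability

Let $\gamma:[0,1]\to\mathcal E^1$ be the geodesic from a bounded potential $u$ to $v\in\mathcal E^1$. Put
$$\xi_u(v)=\inf_{0<t\le1}\frac{\gamma_t-u}{t}.$$
The quotient is nondecreasing in $t$, so $\xi_u(\gamma_t)=t\,\xi_u(v)$. In particular $\xi_0(\ell_t)=t\dot\ell$ for $\ell\in\mathcal R$. We rearrange $\xi_u(v)$ with respect to $\mu_u$.

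**Lemma 1.** *For $u,u'\in\mathcal H$ and $v,v'\in\mathcal E^1$,*
$$\|\xi_u(v)-\xi_u(v')\|_{L^1(\mu_u)}\le d_1(v,v'),\qquad\|\xi_u(v)^\uparrow-\xi_{u'}(v)^\uparrow\|_1\le d_1(u,u').$$

*Proof.* If $v_j\in\mathcal H$ decrease to $v$, then $\xi_u(v_j)$ decreases to $\xi_u(v)$, because infima commute. So the two integral identities of (G1) hold for all $v\in\mathcal E^1$.

Put $w=v\wedge v'$. By monotonicity, $\|\xi_u(v)-\xi_u(w)\|_{L^1(\mu_u)}=E(v)-E(w)$, and likewise for $v'$. Adding these gives the first inequality.

For smooth $v$, (G1) gives $\xi_u(v)^\uparrow=(-\xi_v(u))^\uparrow$. The second inequality then follows from the first, applied with base point $v$. It extends to $v\in\mathcal E^1$ by density. ∎

**Proposition 2.** *For every $u\in\mathcal H$, the function $Q=s_u^\uparrow$ is semistable.*

*Proof.* By (G4) and the rearrangement inequality,
$$M(u)-M(v)\le\langle Q,\xi_u(v)^\uparrow\rangle=d_Q(u,v)\qquad(v\in\mathcal E^1).$$
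For $v=\ell_t$, Lemma 1 bounds the right side by $t\langle Q,P_\ell\rangle+\|Q\|_\infty d_1(0,u)$. Divide by $t$ and let $t\to\infty$. ∎

Replacing $\ell_t$ by $\ell_{\lambda t}+ct$, with $\lambda>0$, replaces $\dot\ell$ by $\lambda\dot\ell+c$. It multiplies $\mathbf M$, $\mathbf M_Q$ and $\|\ell\|$ by $\lambda$. So every nontrivial ray can be *normalized* to have $\int\dot\ell\,\mu=0$ and $\|\ell\|=1$. Equivalently, it has unit speed and lies in $\{E=0\}$.

Let $\mathcal K$ be the set of normalized rays with $\mathbf M\le1$, with the topology of locally uniform convergence. Since $\mathbf M(\ell)=\sup_tM(\ell_t)/t$, the slope $\mathbf M$ is lower semicontinuous, and $\mathcal K$ is compact by (G2).

**Lemma 3.** *Give $\mathcal Q$ the $L^1$ topology. The map $(Q,\ell)\mapsto\mathbf M_Q(\ell)$ is lower semicontinuous on $\mathcal Q\times\mathcal K$. The stable elements form an open subset of $\mathcal Q$.*

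*Proof.* Let $(Q_j,\ell^j)\to(Q,\ell)$. Then $\widehat Q_j\to\widehat Q$ uniformly. By Lemma 1, $P_{\ell^j}\to P_\ell$ in $L^1$, so the positive measures $dP_{\ell^j}$ converge vaguely to $dP_\ell$ on $(0,1)$. Lower semicontinuity follows from (4).

A normalized ray outside $\mathcal K$ has $\mathbf M_Q\ge\mathbf M>1$. By compactness of $\mathcal K$, it follows that $Q$ is stable exactly when $\mathbf M_Q>0$ on $\mathcal K$, and that this condition is open. ∎

For $u\in C^2(X)$ with $\omega_u>0$, put $h_u=-\xi_u(0)$. This is the terminal velocity of the geodesic from $0$ to $u$. By (G1),
$$h_u^\uparrow=\xi_0(u)^\uparrow\qquad(u\in\mathcal H). \tag{6}$$

**Lemma 4.** *The map $u\mapsto h_u$ is continuous from $\{u\in C^2:\omega_u>0\}$ to $C^0(X)$.*

*Proof.* Let $\gamma$ be the geodesic from $u$ to $0$. Since $u-t\|u\|_\infty\le\gamma_t\le(1-t)u$, we have $|\xi_u(0)|\le\|u\|_\infty$.

Suppose $\omega_{u'}\ge(1-\varepsilon)\omega_u$ with $0<\varepsilon<1$. Then $w=u'-(1-\varepsilon)u$ is $\varepsilon\omega$-psh. Hence
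$$(1-\varepsilon)\gamma_t+w-t\|w\|_\infty$$
is a subgeodesic. It equals $u'$ at $t=0$ and is nonpositive at $t=1$, so it lies below the geodesic from $u'$ to $0$. Comparing derivatives at $t=0$ gives
$$\xi_{u'}(0)\ge\xi_u(0)-2\varepsilon\|u\|_\infty-\|u-u'\|_\infty .$$
Exchanging $u$ and $u'$ proves continuity in the sup norm. Finally, $h_u$ is a continuous function for smooth $u$ by (G1), hence for all $u$ by approximation. ∎

## 4. Rearranging continuously by diffeomorphisms

The next lemma says that the rearrangement inequality is nearly attained by volume-preserving diffeomorphisms, continuously in a parameter. Permuting small cells in this way is a classical device; see [AK].

**Lemma 5.** *Let $f\in C^0(X)$, let $\mathcal C\subset C^0(X)$ be compact, and let $\varepsilon>0$. There are smooth $\mu$-preserving diffeomorphisms $\sigma_k$, for $k\in\mathcal C$, isotopic to the identity and depending continuously on $k$ in the $C^\infty$ topology, such that*
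$$\int(f\circ\sigma_k)\,k\,\mu\ge\langle f^\uparrow,k^\uparrow\rangle-\varepsilon .$$

*Proof.* Fix a small $\eta>0$. The implied constants below depend only on $\|f\|_\infty$ and $\sup_{\mathcal C}\|k\|_\infty$.

*Discretization.* Use finitely many disjoint oriented charts in which $\mu$ is Lebesgue measure. In them choose disjoint congruent closed cubes $B_1,\dots,B_m$ of total measure at least $1-\eta$. Take them so small that $f$ and all $k\in\mathcal C$ oscillate by at most $\eta$ on each. Pick $x_i\in B_i$. For a permutation $\pi\in\mathfrak S_m$ put
$$c_\pi(k)=\frac1m\sum_if(x_{\pi(i)})\,k(x_i).$$
The quantile functions of the samples $(f(x_i))$ and $(k(x_i))$ are $O(\eta)$-close in $L^1$ to $f^\uparrow$ and $k^\uparrow$. Hence $\max_\pi c_\pi(k)=\langle f^\uparrow,k^\uparrow\rangle+O(\eta)$.

Choose a continuous partition of unity $(\lambda_\pi)$ on $\mathcal C$ subordinate to the open sets $\{c_\pi>\max_{\pi'}c_{\pi'}-\eta\}$. Then
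$$\sum_\pi\lambda_\pi(k)c_\pi(k)=\langle f^\uparrow,k^\uparrow\rangle+O(\eta). \tag{7}$$

*Elementary isotopies.* Divide each $B_i$ into $\nu$ congruent subcubes. Shrink them slightly and round their corners. This gives disjoint, smoothly embedded closed balls $B_{i,j}\subset B_i$, for $1\le j\le\nu$. They are translates of one another in the charts, and their total measure is at least $1-2\eta$.

The open set $W_j=X\setminus\bigcup_{j'\ne j}\bigcup_iB_{i,j'}$ is connected, since $\dim_{\mathbb R}X\ge2$. For each $\pi$ there is a smooth $\mu$-preserving isotopy $\vartheta^{j,\pi}_r$, $0\le r\le1$, compactly supported in $W_j$, with
$$\vartheta_0^{j,\pi}=\mathrm{id},\qquad\vartheta_1^{j,\pi}(B_{i,j})=B_{\pi(i),j}.$$
Indeed, the disc theorem gives a compactly supported isotopy whose final map is the required translation near each ball. Moser's theorem [Mo], applied with compact support in the connected complement of the balls, makes the final map $\mu$-preserving. The parametric form of Moser's theorem in $W_j$ then corrects the isotopy without changing its endpoints.

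*Assembly.* Fix an order on $\mathfrak S_m$. Cut $[0,\nu]$ into consecutive intervals $I_\pi(k)$ of lengths $\nu\lambda_\pi(k)$. Let $r_{j,\pi}(k)$ be the length of $[j-1,j]\cap I_\pi(k)$. Define $\sigma_k$ as the composition, in a fixed order, of all the maps $\vartheta^{j,\pi}_{r_{j,\pi}(k)}$. It depends continuously on $k$.

Suppose $[j-1,j]\subset I_\pi(k)$. The only factor with index $j$ that can differ from the identity is $\vartheta_1^{j,\pi}$. Factors with index $j'\ne j$ fix $\bigcup_iB_{i,j}$ pointwise. Thus $\sigma_k(B_{i,j})=B_{\pi(i),j}$ for all $i$.

For each $\pi$, the number of such $j$ is within $2$ of $\nu\lambda_\pi(k)$. Therefore
$$\int(f\circ\sigma_k)\,k\,\mu=\sum_\pi\lambda_\pi(k)c_\pi(k)+O(\eta+m!/\nu).$$
Choose $\eta$ small, then $\nu$ large, and use (7). ∎

## 5. The existence theorem

**Theorem 6.** *Let $\mathcal F$ be a nonempty set of smooth functions of $\mu$-mean zero. Suppose that for each $\ell\in\mathcal K$ some $f\in\mathcal F$ satisfies $\mathbf M_{f^\uparrow}(\ell)>0$. Then there is $u\in\mathcal H$ with*
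$$s_u=\sum_{i=1}^Na_i\,f_i\circ\Phi_i .$$
*Here the $f_i\in\mathcal F$ are distinct, $a_i\ge0$, $\sum a_i=1$, and the $\Phi_i$ are diffeomorphisms isotopic to the identity with $\Phi_i^*\omega^n=\omega_u^n$.*

*Proof.* By Lemma 3 and compactness, finitely many $f_1,\dots,f_N$ suffice in the hypothesis. Put $B=\max_i\|f_i\|_\infty$ and
$$D(u)=\max_i\,\langle f_i^\uparrow,\xi_0(u)^\uparrow\rangle\qquad(u\in\mathcal E^1).$$
The function $D$ is nonnegative and invariant under adding constants. It is $d_1$-Lipschitz by Lemma 1, and linear along geodesics starting at $0$.

**Step 1: coercivity.** We claim there are $\delta,C>0$ with
$$M+D\ge\delta\,d_1(0,\cdot)-C\quad\text{on }\mathcal H\cap\{E=0\}. \tag{8}$$
Otherwise there are $u_j$ in this set with $(M+D)(u_j)\le T_j/j-j$, where $T_j=d_1(0,u_j)$. By (G3), $T_j\to\infty$.

Along the unit-speed geodesic $\gamma^j$ from $0$ to $u_j$, convexity gives $(M+D)(\gamma^j_t)\le t/j$. By (G2), a subsequence converges to a normalized ray $\ell$ with $(M+D)(\ell_t)\le0$. Then $\ell\in\mathcal K$ and $\mathbf M_{f_i^\uparrow}(\ell)\le0$ for every $i$. This is a contradiction.

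**Step 2: an a priori estimate.** Choose $K>0$ such that $\theta=\mathrm{Ric}(\omega)+K\omega$ is Kähler. Suppose $u\in\mathcal H$, $g\in C^\infty(X)$ and $t\in[0,1]$ satisfy $\int u\mu=0$ and
$$s_u=tg+(1-t)(\mathrm{tr}_u\theta-\bar\theta),\qquad|g|\le B,\qquad\int g\,h_u\,\mu_u\ge D(u)-1. \tag{9}$$
We claim that
$$\|u\|_{C^{3,\alpha}}<R,\qquad\omega_u>\omega/R, \tag{10}$$
where $\alpha\in(0,1)$ is fixed and $R>1$ is independent of $u$, $g$ and $t$.

Apply (G4) with $v=0$ and $r=1-t$:
$$M(u)+(1-t)J_\theta(u)\le-t\int g\,h_u\,\mu_u\le1-tD(u).$$
Since $M+J_\theta=H+KJ_\omega$, this reads
$$t\,(M+D)(u)+(1-t)(H+KJ_\omega)(u)\le1 .$$
By (8) and (G3), $d_1(0,u-E(u))$ is bounded. The same inequality and (G3) then bound $H(u)$. The equation in (9) can be written
$$\Delta_uF_u=-\big(\bar S+tg-(1-t)\bar\theta\big)+\mathrm{tr}_u\big(\mathrm{Ric}(\omega)-(1-t)\theta\big).$$
So (G5), with $p$ large, bounds $\|u\|_{C^{3,\alpha}}$ and $\|F_u\|_\infty$. This proves (10).

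**Step 3: choice of the right-hand side.** In the Banach space $\{u\in C^{3,\alpha}:\int u\mu=0\}$, let $\Omega\ni0$ be the bounded open set defined by (10). Let $Z\supset\overline\Omega$ be defined by the corresponding non-strict inequalities. Give $Z$ the $C^{3,\alpha/2}$ topology, in which it is compact.

For $u\in Z$, solve $\operatorname{div}\nabla w=e^{F_u}-1$ in the background metric. Let $\Psi_u$ be the time-one flow of Moser's vector field
$$\frac{\nabla w}{(1-r)e^{F_u}+r},\qquad0\le r\le1 .$$
Then $(\Psi_u)_*\mu_u=\mu$. The $C^1$ diffeomorphism $\Psi_u$ depends continuously on $u\in Z$. It is of class $C^l$ if $u\in C^{l+2,\alpha}$.

By Lemma 4, $k_u=h_u\circ\Psi_u^{-1}$ defines a continuous map $Z\to C^0(X)$. Apply Lemma 5 to its image and to each $f_i$, with $\varepsilon=\frac12$, to obtain diffeomorphisms $\sigma^i_{k_u}$. Choose a continuous partition of unity $(a_i)$ on $Z$ subordinate to the open sets
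$$\Big\{u:\ \langle f_i^\uparrow,k_u^\uparrow\rangle>\max_j\langle f_j^\uparrow,k_u^\uparrow\rangle-\tfrac12\Big\}.$$
Define
$$G(u)=\sum_ia_i(u)\;f_i\circ\sigma^i_{k_u}\circ\Psi_u .$$
The map $G:Z\to C^1(X)$ is continuous, hence bounded. It satisfies $|G(u)|\le B$ and $\int G(u)\mu_u=0$. For smooth $u\in Z$, a change of variables and (6) give
$$\int G(u)\,h_u\,\mu_u=\sum_ia_i(u)\int(f_i\circ\sigma^i_{k_u})\,k_u\,\mu\ \ge\ D(u)-1. \tag{11}$$
There is no circularity here, because $R$ was fixed before $G$ was chosen.

**Step 4: degree.** For $(t,u)\in[0,1]\times\overline\Omega$, solve
$$-\Delta_uF=tG(u)+(1-t)(\mathrm{tr}_u\theta-\bar\theta)-\mathrm{tr}_u\mathrm{Ric}(\omega)+\bar S,\qquad\int e^F\mu=1. \tag{12}$$
The right side has $\mu_u$-mean zero and is bounded in $C^1$. So $F$ exists, is unique, and is bounded in $C^{2,\alpha}$.

By Yau's theorem [Ya], there is a unique $v=T_t(u)$ with
$$\omega_v>0,\qquad\omega_v^n=e^F\omega^n,\qquad\int v\mu=0.$$
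Yau's estimates and the Evans–Krylov and Schauder estimates bound $v$ in $C^{4,\alpha}$. (They also give existence at this regularity, by approximation.) These bounds and uniqueness show that $(t,u)\mapsto T_t(u)$ is continuous and compact in $C^{3,\alpha}$.

Let $u=T_t(u)$, so that $F=F_u$. If $u\in C^{l+2,\alpha}$ with $l\ge1$, then $G(u)\in C^l$. Hence $F\in C^{l+1,\alpha}$ by (12), and so $u\in C^{l+3,\alpha}$. Thus $u$ is smooth. By (11) and (12), it satisfies (9) with $g=G(u)$. Step 2 gives $u\in\Omega$. Therefore no $T_t$ has a fixed point on $\partial\Omega$.

At $t=0$ the right side of (12) is $-K\Delta_uu$, so $F=Ku+c$. Continue the homotopy by taking $F=\kappa u+c$, with $\kappa$ decreasing from $K$ to $0$ and $c$ fixed by $\int e^F\mu=1$. At a fixed point, the maximum principle gives
$$\kappa\max u+c\le0\le\kappa\min u+c.$$
So $F=0$, and hence $u=0\in\Omega$. For $\kappa=0$ the map is identically zero.

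The Leray–Schauder degree of $\mathrm{id}-T_1$ on $\Omega$ is therefore $1$. A fixed point of $T_1$ is smooth and satisfies $s_u=G(u)$. Take $\Phi_i=\sigma^i_{k_u}\circ\Psi_u$. ∎

## 6. Reduction to bounded rays and test configurations

Call a ray *bounded* if each $\ell_t$ is bounded. Then $|\ell_t|\le Ct$ and $P_\ell\in L^\infty$. Darvas and Lu [DL, Theorem 1.5] proved that every $\ell\in\mathcal R$ is a decreasing limit of bounded rays $\ell^j$ with $\mathbf M(\ell^j)\to\mathbf M(\ell)$. By monotonicity and Lemma 1,
$$P_\ell\le P_{\ell^j}\le C,\qquad P_{\ell^j}\to P_\ell\ \text{ in }L^1. \tag{13}$$

**Proposition 7.** *In the polarized case, let $\ell$ be a bounded ray with $\mathbf M(\ell)<\infty$. There are $\ell^j\in\mathcal T$ such that the $P_{\ell^j}$ are uniformly bounded, $P_{\ell^j}\to P_\ell$ in $L^1$, and $\limsup\mathbf M(\ell^j)\le\mathbf M(\ell)$.*

We use the following results on non-Archimedean potentials.

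**(N1)** [BBJ, L1] Finite-energy potentials $\phi$ correspond bijectively to maximal rays $\ell^\phi$. The correspondence preserves order in both directions, sends a constant $c$ to the ray $ct$, and satisfies $E(\ell^\phi_t)=tE^{\rm NA}(\phi)$. Every ray with $\mathbf M<\infty$ is maximal. Moreover $M^{\rm NA}(\phi)\le\mathbf M(\ell^\phi)$, with equality for test configurations.

**(N2)** [BJ1, L1] Let $A$ be the log discrepancy and $H^{\rm NA}(\phi)=\int A\,\mathrm{MA}(\phi)$. Then $M^{\rm NA}-H^{\rm NA}$ is strongly continuous. Every $\phi$ is a decreasing limit of potentials of test configurations, and attains its supremum at the trivial valuation. Also
$$\int(\phi'-\phi)\,\mathrm{MA}(\phi')\le E^{\rm NA}(\phi')-E^{\rm NA}(\phi)\le\int(\phi'-\phi)\,\mathrm{MA}(\phi).$$

**(N3)** [BFJ, BJ1, L2] Let $\rho:\mathcal X\to X\times\mathbb P^1$ be an snc model. Let $g$ be the function defined by a $\mathbb Q$-divisor $\Gamma$ supported on $\mathcal X_0$, and let $\phi_g$ be its psh envelope. Then $\mathrm{MA}(\phi_g)$ is supported on those valuations of components of $\mathcal X_0$ at which $\phi_g=g$.

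**(N4)** [Tr, Theorem B, Corollary A and the remarks following them] In (N3), let $\phi_{g,m}\le\phi_g$ be the potential of the semiample test configuration obtained by resolving the relative base ideal of $m(\rho^*L+\Gamma)$. As $m\to\infty$ through sufficiently divisible integers, $\phi_{g,m}\to\phi_g$ strongly and $H^{\rm NA}(\phi_{g,m})\to H^{\rm NA}(\phi_g)$.

The idea of perturbing by the log discrepancy, used below, appears in [DZ, P4].

*Proof of Proposition 7.* Write $\ell=\ell^\phi$. After adding an integer we may assume $0\le\phi\le C$. By (N1), $H^{\rm NA}(\phi)<\infty$.

Fix a rational $\varepsilon>0$. Choose the potential $\chi$ of a test configuration with
$$\phi\le\chi\le C+1,\qquad\int(\chi-\phi)\,\mathrm{MA}(\phi)\le\varepsilon^2 .$$
Choose an snc model $\mathcal X$ on which $\chi$ is defined. Let $A_{\mathcal X}$ be the function defined by the divisor $K_{\mathcal X/X\times\mathbb P^1}+\mathcal X_{0,\rm red}-\mathcal X_0$. It satisfies $0\le A_{\mathcal X}\le A$, and $A_{\mathcal X}=A$ at the valuations of the components of $\mathcal X_0$.

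Put $g=\chi+\varepsilon A_{\mathcal X}$. Since $A$ vanishes at the trivial valuation, $\phi\le\chi\le\phi_g\le C+1$. By (N3) and (N2),
$$\begin{aligned}
\varepsilon H^{\rm NA}(\phi_g)&=\int(\phi_g-\chi)\,\mathrm{MA}(\phi_g)\le\int(\phi_g-\phi)\,\mathrm{MA}(\phi_g)\\
&\le E^{\rm NA}(\phi_g)-E^{\rm NA}(\phi)\le\int(\phi_g-\phi)\,\mathrm{MA}(\phi)\le\varepsilon^2+\varepsilon H^{\rm NA}(\phi).
\end{aligned}$$
Thus $H^{\rm NA}(\phi_g)\le H^{\rm NA}(\phi)+\varepsilon$. Since $\phi_g\ge\phi$ and the energies converge, $\phi_g\to\phi$ strongly as $\varepsilon\to0$.

The divisor $\Gamma$ defining $g$ is effective, because $g\ge0$. Since $\rho^*L$ is semiample, the base ideal in (N4) contains $\mathcal O(-m\Gamma)$. Hence
$$0\le\phi_{g,m}\le\phi_g\le C+1 .$$
Take a diagonal sequence in $\varepsilon$ and $m$, and let $\ell^j$ be the corresponding rays. Then $0\le P_{\ell^j}\le C+1$. By (N1), (N2) and (N4), $\limsup\mathbf M(\ell^j)\le\mathbf M(\ell)$.

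For ordered potentials, the $L^1$ distance between the velocities of their rays equals the difference of their energies. Applying this to $\phi\le\phi_g$ and $\phi_{g,m}\le\phi_g$ gives $P_{\ell^j}\to P_\ell$. ∎

**Corollary 8.** *Stability, semistability, the threshold $\lambda_0(f)$, and the right sides of (2) and (3) are unchanged if $\mathcal R$ is replaced by the set of bounded rays. In the polarized case they are unchanged if $\mathcal R$ is replaced by $\mathcal T$.*

*Proof.* Only rays for which $\mathbf M(\ell)$ and the relevant quantity $\langle Q,P_\ell\rangle$, $\int\psi(P_\ell)$ or $N_p(\ell)$ are finite matter. By dominated convergence, that quantity and $\|\ell\|$ converge along the approximation (13), and also along that of Proposition 7. In both cases $\limsup\mathbf M(\ell^j)\le\mathbf M(\ell)$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** If $f^\uparrow$ is stable, apply Theorem 6 with $\mathcal F=\{f\}$. Conversely, (1) implies $s_u^\uparrow=f^\uparrow$, which is semistable by Proposition 2.

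Proposition 2 with $u=0$ gives $-\mathbf M(\ell)\le\|s_0\|_\infty\|\ell\|$. Together with (5), this shows $\lambda_0<\infty$. For $\lambda>\lambda_0$,
$$\mathbf M_{\lambda f^\uparrow}(\ell)\ge(\lambda-\lambda_0)\langle f^\uparrow,P_\ell\rangle,$$
so $\lambda f^\uparrow$ is stable by (5). For $0\le\lambda<\lambda_0$ it is not semistable. ∎

**Proof of Theorem B.** Each $s_u^\uparrow$ is semistable. It extends continuously to $[0,1]$ because $X$ is connected. By Corollary 8, semistability can be tested on rays with $P_\ell\in L^\infty$, so it is closed under $L^1$ limits. This proves one inclusion.

Conversely, let $Q\in L^q$ be semistable, and continuous on $[0,1]$ if $q=\infty$. By (5), $Q_\varepsilon(t)=Q(t)+\varepsilon(2t-1)$ is stable for every $\varepsilon>0$.

Choose a continuous map $\tau:X\to[0,1]$ pushing $\mu$ to Lebesgue measure. For example, compose a Morse function with its distribution function. Approximate $Q_\varepsilon\circ\tau$ in $L^q(\mu)$ by smooth functions $f_j$ of mean zero. Then $f_j^\uparrow\to Q_\varepsilon$ in $L^q$.

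By Lemma 3, $f_j^\uparrow$ is stable for large $j$. By Theorem A, $f_j^\uparrow=s_{u_j}^\uparrow$ for some $u_j\in\mathcal H$. Now let $\varepsilon\to0$.

Convexity follows because the defining inequalities are affine in $Q$. ∎

**Proof of Corollary C.** By [BHJ] and Corollary 8, K-semistability means that $Q=0$ is semistable. In that case every nonzero $Q\in\mathcal Q$ is stable, by (5). So 1 implies 2.

Given $g$ as in 3, choose a smooth positive probability measure $\mu'$ with $\int g\mu'=\bar S$. Moser's theorem gives a diffeomorphism $\sigma$ with $\sigma_*\mu=\mu'$. Applying 2 to $g\circ\sigma-\bar S$ proves 3.

Condition 3 implies 4, by taking $g$ uniformly close to $\bar S$. Condition 4 implies 1, by Theorem B. ∎

**Proof of Theorem D.** Let $m$ be the right side of (2). Proposition 2 and Young's inequality give
$$\mathbf M(\ell)+\int_0^1\psi(P_\ell)+\int_X\psi^*(s_u)\mu_u\ \ge\ \mathbf M(\ell)+\langle s_u^\uparrow,P_\ell\rangle\ \ge\ 0 .$$
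So the left side of (2) is at least $m$. Trivial rays show that $m\ge\psi^*(0)$.

Fix $\varepsilon>0$. Let $\mathcal F$ be the set of smooth mean-zero $f$ with $\int\psi^*(f)\mu<m+\varepsilon$; it contains $0$. We check the hypothesis of Theorem 6. For $\ell\in\mathcal K$ define
$$W(a,b)=\inf\Big\{\int\psi^*(f)\mu:\ f\in C^\infty(X),\ \int f\mu=a,\ \int f\dot\ell\,\mu=b\Big\}.$$
The constraints can always be met, since $\dot\ell$ is not constant. Jensen's inequality gives $W(a,b)\ge\psi^*(a)$. Thus $W$ is finite and convex on $\mathbb R^2$, hence continuous.

Put $b=\max\{0,-\mathbf M(\ell)\}$. We claim $W(0,b)\le m$. If $b=0$, this holds because $W(0,0)=\psi^*(0)$.

If $b>0$, take a subgradient $(c,\lambda)$ of $W$ at $(0,b)$. Since $W(0,b)\ge W(0,0)$, we have $\lambda\ge0$. Fenchel's identity gives
$$\begin{aligned}
W(0,b)&=\lambda b-\sup_{f\in C^\infty}\int\big(f\,(c+\lambda\dot\ell)-\psi^*(f)\big)\mu\\
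&=-\lambda\mathbf M(\ell)-\int\psi(c+\lambda\dot\ell)\,\mu\ \le\ m .
\end{aligned}$$
To compute the supremum, maximize pointwise over $|f|\le r$, approximate the maximizer boundedly almost everywhere by smooth functions, and let $r\to\infty$. The last inequality uses the ray $\ell_{\lambda t}+ct$.

By continuity, $W(0,b')<m+\varepsilon$ for some $b'>b$. So some $f\in\mathcal F$ satisfies
$$\langle f^\uparrow,P_\ell\rangle\ge\int f\dot\ell\,\mu>-\mathbf M(\ell).$$
Theorem 6 and convexity of $\psi^*$ now give $u\in\mathcal H$ with $\int\psi^*(s_u)\mu_u<m+\varepsilon$. This proves (2).

Now let $m$ be the right side of (3). Proposition 2 and Hölder's inequality show that the left side is at least $m$. By $L^p$–$L^q$ duality and smoothing,
$$\sup\Big\{\int f\dot\ell\,\mu:\ f\in C^\infty,\ \int f\mu=0,\ \|f\|_q\le1\Big\}=N_p(\ell)\in(0,\infty]\qquad(\ell\in\mathcal K).$$
So the set of smooth mean-zero $f$ with $\|f\|_q\le m+\varepsilon$ satisfies the hypothesis of Theorem 6. The resulting metric has $\|s_u\|_{L^q(\mu_u)}\le m+\varepsilon$. This proves (3). ∎
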